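\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vmc}{\textsc{Vertex Multiway Cut}}
\newcommand{\defproblem}[3]{\par\medskip\noindent\fbox{\begin{minipage}{.97\textwidth}#1\\ \textbf{Input:} #2\\ #3\end{minipage}}\par\medskip}
\newcommand{\head}[1]{\par\smallskip\noindent\textbf{#1}}

\title{\vmc{} Admits a Polynomial Kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\vmc{} asks whether deleting at most $k$ non-terminal vertices can separate a set of terminals from each other. The problem has been known to be fixed-parameter tractable for twenty years, and whether it has a polynomial kernel is one of the main open questions in kernelization. The best known kernel has quasi-polynomial size. We give a deterministic polynomial kernel. More generally, for any graph with terminal set $T$, we compute in polynomial time a set of $|T|^{\OO(1)}$ vertices that contains a minimum vertex multicut for every set of requests over $T$. Thus exact vertex multicut-mimicking networks of polynomial size exist, which answers a question of Eiben, Sharma and Wahlstr\"om. The proof uses flows and linear programming, and needs no matroid representations. In contrast, we show that \textsc{(Balanced) Judicious Bipartition} has no polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$.
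\end{abstract}

\section{Introduction}
Since the work of Marx~\cite{Marx}, many graph partitioning problems have been shown to be fixed-parameter tractable (FPT). A recurring idea is to color the graph by the components that a solution leaves behind, and to exploit the fact that a highly connected set is almost monochromatic. This idea underlies the algorithm of Cygan et al.~\cite{Bis} for \textsc{Min Bisection}, and that of Lokshtanov, Saurabh, Sharma and Zehavi~\cite{LSSZ} for \textsc{Balanced Judicious Bipartition}, which was the starting point of our work.

Once a problem is FPT, the next question is whether it has a \emph{polynomial kernel}, that is, a polynomial-time reduction to an equivalent instance of size polynomial in the parameter. For separation problems, the obstacle has been the number of colors, which appears in the exponent of the known polynomial bounds. The basic problem with an unbounded number of colors is the following.

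\defproblem{\vmc\hfill\textbf{Parameter:} $k$}{A graph $G$, a set $T\subseteq V(G)$ of terminals, and an integer $k$.}{\textbf{Question:} Is there a set $S\subseteq V(G)\setminus T$ of size at most $k$ such that no component of $G\setminus S$ contains two terminals?}

\begin{theorem}\label{thm:kernel}
\vmc{} admits a deterministic polynomial kernel.
\end{theorem}

This follows from a structural statement. A \emph{request} is a pair of terminals, possibly equal. A \emph{vertex multicut} for a set of requests is a set of vertices, possibly including terminals, that meets every path between a requested pair.

\begin{theorem}\label{thm:cover}
Given a graph $G$ and $T\subseteq V(G)$, one can compute in deterministic polynomial time a set $W\supseteq T$ of $(|T|+1)^{\OO(1)}$ vertices that contains a minimum vertex multicut for every set of requests over $T$.
\end{theorem}

Theorem~\ref{thm:cover} also gives a polynomial kernel for \textsc{Vertex Multicut} parameterized by $k$ plus the number of requests. We prove it for cuts in hypergraphs of unbounded rank, a setting that contains both vertex cuts and edge cuts. The exponents are very large absolute constants, which we have not tried to optimize.

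So the number of colors does not prevent kernelization. Separate budgets do, already for two colors. In \textsc{Judicious Bipartition} (JB), one must split the vertices of a multigraph into $V_1$ and $V_2$ so that $V_i$ spans at most $k_i$ edges. The balanced version (BJB) also prescribes $|V_1|$.

\begin{theorem}\label{thm:jb}
Unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, neither JB nor BJB has a polynomial kernel parameterized by $k_1+k_2$.
\end{theorem}

\head{Structural Results.}
Kratsch and Wahlstr\"om~\cite{KW} used representative sets in matroids to show that $\OO(|T|^{s+1})$ vertices cover a minimum cut for every partition of $T$ into at most $s$ parts. For edge cuts and arbitrary partitions, Wahlstr\"om~\cite{Wah} proved that $k^{\OO(\log k)}$ edges suffice, where $k$ is the total degree of the terminals. He computed a covering set of size $k^{\OO(\log^3k)}$ in randomized polynomial time. Very recently, Eiben, Sharma and Wahlstr\"om~\cite{ESW} preserved all vertex multicuts of size at most $c$ with $|T|^7c^{\OO(\log c)}$ vertices. They left open whether a graph of polynomial size can preserve all multicut values, that is, whether polynomial \emph{multicut-mimicking networks} exist. The torso of the set $W$ in Theorem~\ref{thm:cover} is such a graph.

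\head{Algorithmic Results.}
\textsc{Multiway Cut} is NP-hard for three terminals~\cite{DJPSY}. The vertex version is FPT~\cite{Marx}, and can be solved in time $2^kn^{\OO(1)}$~\cite{CPPW}. Polynomial kernels were known for a constant number of terminals and for deletable terminals~\cite{KW}, and for planar graphs~\cite{JPL}. The best general kernel was the quasi-polynomial one of~\cite{ESW}. Two neighboring questions were settled this year. Koana and Kumabe~\cite{KK} derandomized the cut-covering lemma of~\cite{KW}, and with it the kernel for \textsc{Odd Cycle Transversal}. \textsc{Directed Feedback Vertex Set} was shown to have no polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$~\cite{D1,D2}.

\head{Our Approach.}
The proof passes through a sequence of increasingly specialized problems. Following~\cite{KW,Wah}, Section~\ref{sec:kernel} reduces everything to marking a small set that contains all \emph{essential} hyperedges, namely those that lie in every minimum multicut for some set of requests. Section~\ref{sec:mark} does this recursively. Each call works in a region and keeps three numbers: the size $d$ of its boundary, a bound $c$ on the part of the solution that meets it, and the additional cost $\gamma$ of separating it from the terminals together with a set known to be monochromatic. Every step restricts attention to an $r^{-\OO(1)}$ fraction of the candidates, for some $r$, and reduces one of the three numbers by a factor $r^{\Omega(1)}$. It is important that $r$ may be a constant. Losing a factor $k^{\OO(1)}$ each time a number is halved would again give $k^{\OO(\log k)}$.

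The steps are described in Section~\ref{sec:refine}. They rely on \emph{walls}, which are sets that are \emph{exactly} monochromatic whenever the solution is small near them. If the boundary of the region is shared by many walls, we show that most of it must be deleted, and this reduces $c$. Otherwise, we reduce $d$, or we follow a flow to a wall of a known color and reduce $\gamma$. Section~\ref{sec:walls} finds the walls. Its main argument alternates two estimates, in the manner of De Giorgi's iteration for elliptic equations. If the minority colors cover few candidates, then they have a small boundary in most of the region. If they have a small boundary, then they cover even fewer candidates, unless the region falls apart into many pieces. Section~\ref{sec:jb} proves Theorem~\ref{thm:jb}.

\section{Preliminaries}
\head{Hypergraphs.}
A hypergraph $H$ has a set $V(H)$ of \emph{nodes} and a multiset $E(H)$ of hyperedges. For $Y\subseteq V(H)$, let $E(Y)$ be the set of hyperedges contained in $Y$, and $\delta(Y)$ the set of hyperedges that meet both $Y$ and its complement. A \emph{path} is a sequence of distinct hyperedges in which consecutive ones intersect. Paths are \emph{disjoint} if they share no hyperedge, and Menger's theorem applies to them. The function $|\delta(\cdot)|$ is symmetric and submodular. Hence
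\begin{equation}\label{eq:posi}
|\delta(P\setminus P')|+|\delta(P'\setminus P)|\le|\delta(P)|+|\delta(P')|.
\end{equation}
It can be minimized in polynomial time over the sets between two given sets, also after adding node weights. We write $[\psi]$ for the $0/1$ value of a condition $\psi$. Throughout, ``compute'' means in deterministic polynomial time.

\head{Witnesses.}
A \emph{network} is a hypergraph $H$ with a set $T$ of terminal nodes. Its \emph{capacity} is the number of hyperedges that meet $T$. Here a request is a pair of distinct terminals, and a \emph{multicut} is a set $S\subseteq E(H)$ whose deletion disconnects all requested pairs. We assume that each hyperedge has a \emph{leaf}, which is a designated non-terminal node that lies in no other hyperedge. Adding leaves does not change the multicuts.

A \emph{witness} is a pair $(S,e)$ such that, for some set of requests, $S$ is a minimum multicut and $e$ belongs to every minimum multicut. We then call $e$ \emph{essential}, and call its leaf the \emph{target} of the witness. The \emph{classes} of the witness are the node sets of the components of $H-S$. Every hyperedge outside $S$ lies within a class, and the target is a class by itself.

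The following exchange argument is all that we use about minimality. It is a form of the isolation argument of~\cite{DJPSY} and of the expansion move of~\cite{BVZ}.

\begin{lemma}\label{lem:ex}
Let $X$ be a class of a witness $(S,e)$, and let $Y\subseteq V(H)\setminus T$. Then
\begin{enumerate}
\item[(a)] $|S\cap E(Y)|+[e\in E(Y)]\le|\{h\in\delta(Y)\setminus S: h\cap X=\emptyset\}|$, and
\item[(b)] $|\delta(Y\cap X)|\le|\delta(Y)|$.
\end{enumerate}
Both statements remain true after a subset of $S\setminus\{e\}$ is deleted from $H$ and from $S$.
\end{lemma}
\begin{proof}
Let $F$ be the set on the right of (a), and let $S'=(S\setminus E(Y))\cup F$. A hyperedge outside $S'$ that meets $X\cup Y$ is contained in $X$ or in $Y$. Any other hyperedge outside $S'$ is outside $S$. So each component of $H-S'$ lies in $X\cup Y$ or in a class. Since $Y$ has no terminals, $S'$ is a multicut for the same requests. Hence $|S'|\ge|S|$, and the inequality is strict if $e\in E(Y)$. This is (a). Deleting members of $S$ does not change $F$, so it preserves (a). Finally, (b) follows from (a), because $\delta(Y\cap X)\setminus\delta(Y)\subseteq S\cap E(Y)$ and $F\subseteq\delta(Y)\setminus\delta(Y\cap X)$.
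\end{proof}

\section{Kernelizing \vmc}\label{sec:kernel}
We first derive Theorems~\ref{thm:kernel} and~\ref{thm:cover} from an algorithm for the following problem.

\defproblem{\textsc{Essential Marking}}{A network $(H,T)$ of capacity $k$.}{\textbf{Output:} A set of $(k+1)^{\OO(1)}$ hyperedges that contains every essential hyperedge.}

\begin{theorem}\label{thm:mark}
\textsc{Essential Marking} can be solved in deterministic polynomial time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Create a node for each edge of $G$, and two terminal nodes $t',t''$ for each $t\in T$. Each vertex $v$ becomes a hyperedge that consists of a leaf, the edges incident to $v$, and, if $v\in T$, the nodes $v'$ and $v''$. Translate a request $(s,t)$ to $(s',t'')$. Vertex multicuts then correspond to multicuts of this network, whose capacity is $|T|$.

Apply Theorem~\ref{thm:mark}. If some unmarked hyperedge $h$ contains no terminal, identify its nodes, delete it, and start again. The multicuts of the new network are exactly the old multicuts that avoid $h$. As $h$ is not essential, no optimum changes. When the process stops, let $W$ consist of the vertices whose hyperedges remain.
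\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
We first bound $|T|$. Reject if $k<0$ or two terminals are adjacent. Compute a $2$-approximate solution $M$~\cite{GVY}, and reject if $|M|>2k$. Suppose some $v\in M$ is adjacent to $k+2$ components of $G\setminus M$ that contain terminals. Then $v$ is in every solution of size at most $k$, so we delete $v$, decrease $k$, and restart. Otherwise, we delete the components of $G$ with at most one terminal. Now $|T|\le2k(k+1)$.

Obtain $G'$ by replacing each terminal with a clique of $k+1$ twins, and request all pairs of copies of different terminals. A set of $k$ vertices spares a copy of every terminal. So the instance is positive if and only if $G'$ has a vertex multicut of size at most $k$. Apply Theorem~\ref{thm:cover} to $G'$ and the set of all copies. Let $G''$ be the \emph{torso} of the resulting set $W$: two vertices of $W$ are adjacent if $G'$ has a path between them with no internal vertex in $W$. A subset of $W$ is a multicut in $G''$ if and only if it is one in $G'$. Finally, for each $t\in T$, add to $G''$ a new terminal adjacent to the copies of $t$. The result is an equivalent instance of \vmc{} with $(k+2)^{\OO(1)}$ vertices.
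\end{proof}

The second paragraph of this proof works for any set of requests, and gives the kernel for \textsc{Vertex Multicut}.

\section{Solving \textsc{Essential Marking}}\label{sec:mark}
A state records what a recursive call knows about the witnesses for which it is responsible.

\begin{definition}
A \emph{state} is a tuple $\Sigma=(D,R,c,D_0,R_0,A)$, where $D_0\subseteq D\subseteq E(H)$, $A\cup R\subseteq R_0\subseteq V(H)\setminus T$, $c\ge0$ is an integer, and no hyperedge of $D$ has its leaf in $R$. We call $R$ the \emph{region}. A witness $(S,e)$ \emph{obeys} $\Sigma$ if its target is in $R$, $D\subseteq S$, at most $c$ hyperedges of $S\setminus D$ meet $R$, and $A$ is contained in a class.
\end{definition}

For $B\subseteq R_0$, let $\rho_0(B)=\min\{|\delta(Y)\setminus D_0|:B\subseteq Y\subseteq R_0\}$. With a state we associate
\[
d=|\delta(R)\setminus D|,\qquad w=Ld,\qquad \gamma=\rho_0(A\cup R)-\rho_0(A),\qquad \Phi(\Sigma)=w^\kappa\bigl(c(\gamma+1)\bigr)^\beta .
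\]
Here $L$, $\kappa$ and $\beta$ are large integer constants, chosen in this order, and $L$ is a square. Shrinking $R$ or enlarging $D$ does not increase $\gamma$. By Lemma~\ref{lem:ex}(a), a witness that obeys $\Sigma$ satisfies $|S\cap E(R)|\le|\delta(R)\setminus S|$. Therefore
\begin{equation}\label{eq:d}
\text{at most $\min(c,d)$ hyperedges of $S\setminus D$ meet $R$.}
\end{equation}
One of them is $e$. So no witness obeys a state with $\Phi=0$, and we always discard such states.

\defproblem{\textsc{State Refinement}}{A state $\Sigma$, and a set $I\subseteq R$ of leaves with $|I|>\Phi(\Sigma)>0$.}{\textbf{Output:} A nonempty set $J\subseteq I$ and a possibly empty list of states $\Sigma_j$ whose regions contain $J$. Every witness that obeys $\Sigma$ and has its target in $J$ must obey some $\Sigma_j$, and $\sum_j\Phi(\Sigma_j)\le\min(|J|/2,\Phi(\Sigma)/4)$.}

\begin{theorem}\label{thm:refine}
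\textsc{State Refinement} can be solved in deterministic polynomial time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mark}]
We define a procedure $\mathrm{Mark}(\Sigma,I)$. It returns at most $\Phi(\Sigma)$ leaves of $I$, including all those that are targets of witnesses obeying $\Sigma$. While $|I|>\Phi(\Sigma)$, it solves \textsc{State Refinement} and removes from $I$ the leaves of $J\setminus\bigcup_j\mathrm{Mark}(\Sigma_j,J)$. Then it returns $I$. Correctness follows by induction on $\Phi$.

An iteration removes at least $|J|/2$ leaves, so the sets $J$ of one call have total size at most $2|I|$. We claim that a call, with all its descendants, solves at most $|I|\Phi(\Sigma)$ instances of \textsc{State Refinement}. By induction, and since $\Phi(\Sigma)\ge4$, one iteration accounts for at most $1+|J|\Phi(\Sigma)/4\le|J|\Phi(\Sigma)/2$ instances. The claim follows by summation.

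Start with $R=R_0=V(H)\setminus T$, $D=D_0=A=\emptyset$, $c=k$, and the set $I$ of all leaves. A minimum multicut has size at most $k$, so every witness obeys this state. Since $d=\gamma=k$, its potential is $(k+1)^{\OO(1)}$.
\end{proof}

\section{Solving \textsc{State Refinement}}\label{sec:refine}
In this section and the next, we fix the state $\Sigma$. A witness always means one that obeys $\Sigma$. We delete $D$ from $H$ and from every $S$, so that $|\delta(R)|=d$. The letters $r$ and $t$ denote integers that are at least $\sqrt L$, and hence larger than any absolute constant we need. Exponents written as $\OO(1)$ do not depend on $L$, $\kappa$ or $\beta$.

\begin{definition}
A \emph{system of order $r$} consists of $r^{100}$ pairwise disjoint subsets of $R$, called \emph{pieces}, and a set $K$ of at most $wr$ hyperedges, called \emph{hubs}, such that $|\delta(Q)\setminus K|\le w/r$ for every piece $Q$. It is \emph{heavy} for a nonempty set $J$ of leaves if every piece contains at least $r^{-\OO(1)}|J|$ of them.
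\end{definition}

The next theorem is proved in Section~\ref{sec:walls}. We call the set $Z$ in its first outcome a \emph{wall}.

\begin{theorem}\label{thm:wall}
Let $Q\subseteq R$ with $|\delta(Q)|\le wr$, let $J\subseteq Q$ be a nonempty set of leaves, and let $E(Q)\subseteq\cE\subseteq E(Q)\cup\delta(Q)$. One can compute one of the following.
\begin{enumerate}
\item[(a)] Sets $J'\subseteq J$ and $Z$, with $J'\subseteq Z\subseteq Q$, $|J'|\ge r^{-\OO(1)}|J|$ and $|\delta(Z)|\le|\delta(Q)|$, such that $Z$ lies in a single class of every witness with $|S\cap\cE|\le w/r^2$.
\item[(b)] A system of order $r$ that is heavy for $J$ and has hub set $\delta(Q)\setminus\cE$.
\item[(c)] A system of order at least $r^4$ that is heavy for $J$.
\end{enumerate}
\end{theorem}

\subsection{Guarding a System}
\begin{definition}
A system of order $r$ is \emph{guarded} if $r^{99}$ of its pieces $Q_i$ are equipped with sets $\emptyset\ne J_i\subseteq Z_i\subseteq Q_i$, where $J_i\subseteq I$ and $|\delta(Z_i)|\le2wr$, such that the following holds for every witness and $x=w/r^8$.
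\begin{enumerate}
\item[(G1)] If $|S\cap E(Q_i)|\le x$, then $Z_i$ lies in a single class.
\item[(G2)] If the target is in $J_i$, then $|S\cap E(Z_i)|>x$.
\end{enumerate}
\end{definition}

We ignore the other pieces. An index $i$ is \emph{dirty} for a witness if $Z_i$ does not lie in a single class, and \emph{clean} otherwise. By \eqref{eq:d} and (G1), fewer than $r^8$ indices are dirty.

\begin{lemma}\label{lem:guard}
Given a system of order $r_1$ that is heavy for $I$, one can compute a guarded system of order $r$, where $r=r_1$ or $r\ge r_1^4$. If $r\le w$, then $|J_i|\ge r^{-\OO(1)}|I|$ for all $i$.
\end{lemma}
\begin{proof}
Let $r$ be the order of the current system. Suppose that $r>w$. Then $x<1$, $|K|<r^2$, and $\delta(Q)\subseteq K$ for every piece $Q$. Choose $r^{99}$ pieces $Q_i$ that contain no leaf of a hub. Let $J_i$ consist of one leaf of $I\cap Q_i$, whose hyperedge is then in $E(Q_i)$. Let $Z_i$ be its component in the hypergraph $(Q_i,E(Q_i))$. Then $\delta(Z_i)\subseteq K$, and (G1) and (G2) hold.

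Suppose that $r\le w$. Choose any $r^{99}$ pieces. Each has $|\delta(Q_i)|\le2wr$. Apply Theorem~\ref{thm:wall} with parameter $r^4$ to $Q_i$, $I\cap Q_i$ and $E(Q_i)$, obtaining $J_i'\subseteq Z_i$. Apply it again, with the same parameter, to $Z_i$, $J_i'$ and $E(Z_i)$, obtaining $J_i\subseteq J_i'$. If any call returns a system, then its order is at least $r^4$, and we restart with that system.

Each restart at least quadruples the logarithm of the order. So the process ends, and the product of all orders encountered is at most the square of the last one. Hence $|J_i|\ge r^{-\OO(1)}|I|$. Since $r\le w$ and $|I|>w^\kappa$, we have $|J_i|\ge2$ for large $\kappa$. The first application gives (G1). The target is a class by itself, so if it is in $J_i$, then $J_i$ does not lie in a single class. Thus the second application gives (G2).
\end{proof}

\subsection{Deleting Hubs}
The next lemma is used both here and in Section~\ref{sec:walls}. It says that if one class contains almost all of a given family of sets, then the solution is small near most of them. The exceptions do not depend on the witness.

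\begin{lemma}\label{lem:cutoff}
Given a family of nonempty subsets of $R$, called blocks, a rational $q>0$ and an integer $m\ge2$, one can compute a set $Y\subseteq R$ with $|\delta(Y)|\le2w$ that contains all but at most $2qm^2$ blocks and has the following property. If a class of a witness contains all but at most $q$ blocks, then $|S\cap E(Y)|\le4w/m$.
\end{lemma}
\begin{proof}
Let $\xi=w/m^2$. For $Y\subseteq R$, let $f(Y)$ be $|\delta(Y)|$ plus $\xi/q$ times the number of blocks not contained in $Y$. Let $f^*=f(Y^*)$ be the minimum of $f$. Then $f^*\le f(R)\le w$.

Consider functions $y:V(H)\to[0,1]$ that vanish outside $R$. Write $Y_\tau=\{v:y(v)>\tau\}$ and $\mathrm{osc}_h(y)=\max_hy-\min_hy$, and extend $f$ by
\[
f(y)=\int_0^1f(Y_\tau)\,d\tau=\sum_h\mathrm{osc}_h(y)+\frac\xi q\sum_{\text{blocks }B}\bigl(1-\min_By\bigr).
\]
This is a convex function with minimum $f^*$. Consider the zero-sum game in which we choose $y$ with $f(y)\le f^*+m\xi$, an opponent chooses $z$ with $f(z)\le f^*+\xi$, and we pay
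\[
\pi(y,z)=\sum_h\mathrm{osc}_h(y)\,\bigl(1-\max_hz\bigr).
\]
Given $z$, with level sets $Z_\theta=\{v:z(v)>\theta\}$, we can answer with $y=z^m$. This is allowed, since
\[
f(y)-f^*=\int_0^1m\theta^{m-1}\bigl(f(Z_\theta)-f^*\bigr)\,d\theta\le m\xi .
\]
Every $h\in\delta(Z_\theta)$ has $\max_hz>\theta$, so
\[
\pi(y,z)\le\int_0^1m\theta^{m-1}(1-\theta)f(Z_\theta)\,d\theta\le\frac{f^*}{m+1}+m\xi\le\frac{2w}m .
\]
Introduce variables $a_h\in[\mathrm{osc}_h(y),1]$ for us and $b_h\in[0,1-\max_hz]$ for the opponent, with payoff $\sum_ha_hb_h$. The game is now bilinear, and both strategy sets are projections of explicit polytopes of polynomial size. By the minimax theorem and linear programming, we can compute one allowed $y$ with $\pi(y,z)\le2w/m$ for all allowed $z$.

Output a level set $Y=Y_\tau$ with $\tau\in[1/2,1)$ and $f(Y)\le f^*+2m\xi\le2w$. It satisfies the bounds on $|\delta(Y)|$ and on the number of missing blocks. Let $X$ be a class that contains all but at most $q$ blocks. By Lemma~\ref{lem:ex}(b), $f(X\cap Y^*)\le f^*+\xi$, so the indicator of $X\cap Y^*$ is an allowed $z$. Therefore
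\[
\int_0^1|\{h\in\delta(Y_{\tau'}):h\cap X=\emptyset\}|\,d\tau'\le\pi(y,z)\le 2w/m .
\]
For some $\tau'<1/2$, the integrand is at most $4w/m$. Apply Lemma~\ref{lem:ex}(a) to $Y_{\tau'}\supseteq Y$.
\end{proof}

A hub that is not deleted gives its color to all clean walls that it meets. By Lemma~\ref{lem:cutoff}, this leaves few of these walls in which the target can lie. We now use this to reduce $c$.

\begin{lemma}\label{lem:hub}
Given a guarded system of order $r$, one can compute an index $i$ and a set $D'$ of hyperedges, none with its leaf in $Z_i$, such that every witness with target in $J_i$ has $D'\subseteq S$, and has at most $7\lfloor w/r\rfloor$ hyperedges of $S\setminus D'$ that meet $Z_i$.
\end{lemma}
\begin{proof}
Let $p=\lfloor w/r\rfloor$ and $K_j=K\cap\delta(Q_j)$. A \emph{$j$-path} is a path that starts with a hub of $K_j$, continues with zero or more hyperedges of $E(Q_j)$, and whose last hyperedge meets $Z_j$.

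For each $j$, repeatedly compute a maximum family of disjoint $j$-paths that start at hubs with no recorded $j$-path. If the family has more than $p$ paths, record them and continue. Otherwise stop. By Menger's theorem, we then obtain a set $C_j$ of at most $p$ hyperedges that meets every $j$-path from a hub with no recorded $j$-path. At most $|K|/(w/r)\le r^2$ families are recorded. So each hyperedge of $E(Q_j)$ is on at most $r^2$ recorded $j$-paths.

For each hub $h$, consider two families of blocks:
\[
\mathcal B_h=\{Z_j:h\in K_j\text{ and }h\text{ meets }Z_j\},\qquad
\mathcal B'_h=\{Z_j:\text{a recorded $j$-path starts with }h\}.
\]
Apply Lemma~\ref{lem:cutoff} to each of them with $q=2r^8$ and $m=4r^8$, so that $4w/m=x$. \emph{Flag} the pair $(h,j)$ if $Z_j$ belongs to one of the two families and is not contained in the corresponding output, or if the leaf of $h$ is in $Q_j$. At most $wr(128r^{24}+1)$ pairs are flagged. As there are $r^{99}$ indices, some $i$ is in at most $p$ flagged pairs. Fix it, and call a hub $h$ flagged if $(h,i)$ is. Let $D'$ be the set of unflagged hubs of $K_i$ that meet $Z_i$.

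Consider a witness with target in $J_i$, and an unflagged hub $h$. By (G2) and Lemma~\ref{lem:cutoff},
\begin{equation}\label{eq:miss}
\text{if $\mathcal B_h$ or $\mathcal B_h'$ includes $Z_i$, then every class fails to contain more than $2r^8$ blocks of that family.}
\end{equation}
If $h\notin S$, then the class containing $h$ contains all clean blocks of $\mathcal B_h$. By \eqref{eq:miss}, it follows that $D'\subseteq S$.

Next, suppose that $h\notin S$ is unflagged and starts a recorded $i$-path. By \eqref{eq:miss}, more than $r^8$ clean blocks $Z_j\in\mathcal B'_h$ lie in classes other than the one containing $h$. For each of them, the recorded $j$-path from $h$ contains a hyperedge of $S\cap E(Q_j)$. By \eqref{eq:d}, at most $wr^2$ recorded paths do so in total. Hence there are at most $\lfloor w/r^6\rfloor\le p$ such hubs $h$.

Let $Y\subseteq Q_i$ be the set of nodes reachable from $Z_i$ through hyperedges of $E(Q_i)\setminus C_i$. Then $\delta(Y)\subseteq C_i\cup\delta(Q_i)$. A hub of $K_i\cap\delta(Y)$ outside $C_i$ starts an $i$-path that avoids $C_i$, so it has a recorded $i$-path. Thus a hyperedge of $\delta(Y)\setminus S$ is in $C_i$, or in $\delta(Q_i)\setminus K$, or is flagged, or was counted in the previous paragraph. By Lemma~\ref{lem:ex}(a), $|S\cap E(Y)|\le4p$. Finally, a hyperedge outside $D'$ that meets $Z_i$ is in $E(Y)$, or in $C_i$, or in $\delta(Q_i)\setminus K$, or is flagged. This gives the bound $7p$.
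\end{proof}

\subsection{Following a Flow}
When $\gamma$ is small, one fixed family of paths carries almost the whole solution inside $R$.

\begin{lemma}\label{lem:track}
One can compute at most $d$ disjoint paths, called \emph{tracks}, each starting with a hyperedge that meets $A$, with the following property. For every witness, at most $\gamma-[e\in E(R)]$ hyperedges of $S\cap E(R)$ fail to be the first member of $S$ on a track. In particular, if $\gamma=0$ then $e\in\delta(R)$.
\end{lemma}
\begin{proof}
For this proof, restore $D\setminus D_0$ to $H$ and to $S$. Let $Y$ attain the minimum in the definition of $\rho_0(A\cup R)$. By Menger's theorem, there are $\rho_0(A)$ disjoint paths from $A$ to the complement of $R_0$. End each of them at its first hyperedge that is not contained in $Y$. Exactly $\gamma$ hyperedges of $\delta(Y)$ are not the end of a path. The tracks are the paths that avoid $D$ and contain a hyperedge of $E(R)$. Each of them also contains a hyperedge of $\delta(R)\setminus D$, so there are at most $d$ tracks.

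Consider a witness and a class $X\supseteq A$. Let $\Gamma$ be the set of paths whose last hyperedge is outside $S$ and disjoint from $X$. Lemma~\ref{lem:ex}(a) gives
\[
|S\cap E(Y)|+[e\in E(R)]\le\gamma+|\Gamma|.
\]
Every path of $\Gamma$ starts at $X$ and ends outside it, so it contains a member of $S$, necessarily in $E(Y)$. Select one such member from each path of $\Gamma$: a member of $D$ if there is one, and the first member of $S$ otherwise. At most $\gamma-[e\in E(R)]$ hyperedges of $S\cap E(Y)$ are not selected. A selected hyperedge in $E(R)\setminus D$ is the first member of $S$ on a track.
\end{proof}

Below, primed letters denote the numbers associated with a new state.

\begin{lemma}\label{lem:chain}
Given a guarded system of order $r$, one can compute an index $i$ and at most $r^{99}$ states whose regions contain $J_i$, such that every witness with target in $J_i$ obeys one of them. Each state has $c'=c$, and satisfies either $d'\le d-x/4$ and $\gamma'\le\gamma$, or $d'\le2wr$ and $\gamma'\le\gamma/2$.
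\end{lemma}
\begin{proof}
Let $\rho(B)=\min\{|\delta(Y)|:B\subseteq Y\subseteq R\}$. We use the first of the following cases that applies.

\emph{Case 1: $\rho(Z_i)\le d-x/4$ for some $i$.} Output one state, with $R$ replaced by a set attaining $\rho(Z_i)$.

\emph{Case 2: $\gamma\ge x/2$.} Take any $i$, and output $(D,R,c,D,R,Z_j)$ for every $j$. Every witness has a clean index, so it obeys one of these states. Moreover, $\gamma'=d-\rho(Z_j)<x/4\le\gamma/2$.

\emph{Case 3: $\rho_0(A\cup Z_i)\le\rho_0(A)+\gamma/2$ for some $i$.} Output one state, with $R$ replaced by $Z_i$.

\emph{Case 4: otherwise.} For every $j$, output the state with $A$ replaced by $A\cup Z_j$. Since Case 3 does not apply, $\gamma'<\gamma/2$. It remains to choose $i$.

For each track, list the indices $j$ such that the track contains a hyperedge of $E(Z_j)$, in order of first appearance. Call the first $r^8$ of them \emph{early} on this track. Choose $i$ that is early on at most $dr^8/r^{99}\le x/2$ tracks. Consider a witness with target in $J_i$, and a class $X\supseteq A$. By (G2) and Lemma~\ref{lem:track}, more than $x-\gamma>x/2$ tracks have their first member of $S$ in $E(Z_i)$. On one of these tracks, $i$ is not early. The hyperedges that precede its first member of $S$ lie in $X$, so $X$ meets $Z_j$ for $r^8$ early indices $j$. One of these indices is clean, and for it $A\cup Z_j\subseteq X$.
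\end{proof}

\subsection{Combining the Steps}
\begin{proof}[Proof of Theorem~\ref{thm:refine}]
If $\gamma=0$, let $J$ be $I$ without the leaves of the $d$ hyperedges of $\delta(R)$. It is nonempty, and contains no target by Lemma~\ref{lem:track}. We output it with the empty list. So assume that $\gamma\ge1$.

Let $r_0=\lfloor\sqrt{w/\min(c,d)}\rfloor$. Then $\sqrt L\le r_0\le w$ and $w\le4cr_0^2$. Apply Theorem~\ref{thm:wall} with parameter $r_0$ to $R$, $I$ and $\cE=E(R)\cup\delta(R)$. By \eqref{eq:d}, every witness has $|S\cap\cE|\le w/r_0^2$. In outcome (a), the set $J'$ has at least two elements and lies in a single class of every witness. So it contains no target, and we output it with the empty list. In the other outcomes we have a system, and take one of three steps.
\begin{enumerate}
\item Suppose that outcome (b) occurs and $r:=r_0\ge L^2$. The system has no hubs. Replace $R$ by any piece $Q$, and let $J=I\cap Q$. Then $d'\le w/r\le dr^{-1/2}$, $c'=c$ and $\gamma'\le\gamma$.
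\end{enumerate}
Otherwise, apply Lemma~\ref{lem:guard}. The order $r$ of the guarded system satisfies $r\ge r_0^4$ or $r=r_0<L^2$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $r\ge r_0^4$, apply Lemma~\ref{lem:hub}. Output $J=J_i$ and the state $(D\cup D',Z_i,7\lfloor w/r\rfloor,D_0,R_0,A)$. If $r>w$, this state is discarded, the list is empty, and we are done. Otherwise, $c'\le28cr_0^2/r\le cr^{-1/4}$, $d'\le2Ldr\le dr^4$ and $\gamma'\le\gamma$.
\item If $r=r_0<L^2$, apply Lemma~\ref{lem:chain}, and output $J=J_i$ with its states. Each has $c'=c$. It has either $d'\le d(1-L^{-16})$ and $\gamma'\le\gamma$, or $d'\le dr^4$ and $\gamma'+1\le\frac34(\gamma+1)$.
\end{enumerate}
There is an absolute constant $C$ such that, in all three steps, $|J|\ge r^{-C}|I|$ and there are at most $r^C$ states. For each new state, the ratio $\Phi(\Sigma_j)/\Phi(\Sigma)$ is at most
\[
r^{-\kappa/2}\ \text{ in step 1},\qquad r^{4\kappa-\beta/4}\ \text{ in step 2},\qquad \max\bigl((1-L^{-16})^\kappa,\ r^{4\kappa}(3/4)^\beta\bigr)\ \text{ in step 3}.
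\]
Recall that $r<L^2$ in step 3. So we can choose $\kappa$, and then $\beta$, such that all these ratios are at most $r^{-2C-1}$. Then $\sum_j\Phi(\Sigma_j)\le r^{-C-1}\Phi(\Sigma)$. This is at most $\Phi(\Sigma)/4$, and at most $|J|/2$ because $\Phi(\Sigma)<|I|$.
\end{proof}

\section{Finding Walls}\label{sec:walls}
It remains to prove Theorem~\ref{thm:wall}. The first two lemmas share the following setting. We are given $Q\subseteq R$, a nonempty set $J\subseteq Q$ of leaves, and a set $\cE\supseteq E(Q)$ of hyperedges. The \emph{traces} are the sets $h\cap Q$ for $h\in\cE$, counted with multiplicity. For $P\subseteq Q$, let $\partial(P)$ be the number of traces that meet both $P$ and $Q\setminus P$. The \emph{mass} of $P$ is $\mu(P)=|P\cap J|/|J|$.

\subsection{Decomposing into Expanders}
We need an expander decomposition whose loss depends on the number of significant parts, and not on the size of $H$. We combine the linear program of Leighton and Rao~\cite{LR}, the rounding of C\u{a}linescu, Karloff and Rabani~\cite{CKR}, and a choice of scale in the spirit of Seymour~\cite{Sey}.

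\begin{lemma}\label{lem:exp}
Let $0<b\le w\sqrt t$ and $|\delta(Q)|\le w\sqrt t$. One can compute either a system of order at least $t$ that is heavy for $J$, or a partition of $Q$ such that
\begin{enumerate}
\item[(i)] $\OO(bt^{1/10})$ traces meet more than one part;
\item[(ii)] the $t^{100}$ heaviest parts have total mass at least $1-1/t$;
\item[(iii)] $\sum_{C}\min(\mu(C\cap P),\mu(C\setminus P))\le\partial(P)/b$ for every $P\subseteq Q$, where $C$ ranges over the parts.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varepsilon=1/1000$, and start with the partition $\{Q\}$. Consider a part $C$ with at least two leaves of $J$, and let $\nu=\mu/\mu(C)$ on $C$. By linear programming, find a pseudometric on $C$ in which two independent $\nu$-random nodes have expected distance $1$, and which minimizes the sum $\Lambda$ of the diameters of the traces contained in $C$.

If $\Lambda\ge b\mu(C)$, keep $C$. By considering scaled cut metrics, we see that a set $P$ with $\nu(C\cap P)=a$ splits at least $2a(1-a)\Lambda\ge b\min(\mu(C\cap P),\mu(C\setminus P))$ traces contained in $C$. So (iii) holds once all parts are kept.

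If $\Lambda<b\mu(C)$, we divide $C$ into parts $C_i$ whose \emph{gain} $g=\sum_i\nu(C_i)^{1-\varepsilon}-1$ is positive, and we split only $\OO(\Lambda g)$ traces contained in $C$. There are two cases.

Suppose that some ball of radius $1/4$ has $\nu$-mass at least $1/2$. The distance $F$ to this ball has expectation at least $1/4$, by the triangle inequality. Integrate over the sets $P=\{F>\tau\}$ for $\tau\ge0$. One of them has $0<\nu(P)\le1/2$ and splits at most $4\Lambda\nu(P)$ traces. The partition $\{P,C\setminus P\}$ has gain at least $(2^\varepsilon-1)\nu(P)$.

Otherwise, for $j\ge1$, let $G_j$ be the set of nodes of $J\cap C$ whose ball of radius $4^{-j}$ has $\nu$-mass at most $2^{-2^{j-1}}$. Then $G_1=J\cap C$, and $G_j$ is empty for large $j$. So $\nu(G_j\setminus G_{j+1})\ge2^{-j}$ for some $j$. Choose a maximal set of \emph{centers} in $G_j\setminus G_{j+1}$ at pairwise distance more than $4^{-j}/2$. Their balls of radius $4^{-j-1}$ are disjoint, so there are fewer than $2^{2^j}$ centers. Pick a uniformly random radius in $[4^{-j}/2,4^{-j}]$ and a random order of the centers. Assign each node to the first center within this radius, and let the unassigned nodes form one more part. The assigned parts cover $G_j\setminus G_{j+1}$, and each has $\nu$-mass at most $2^{-2^{j-1}}$. Hence
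\[
g\ge2^{-j}\bigl(2^{\varepsilon2^{j-1}}-1\bigr)=\Omega(8^j).
\]
A trace $h$ is split only if the first center that reaches one of its nodes fails to reach all of them. For the $l$-th closest center to $h$, this has probability at most $2\cdot4^j\,\mathrm{diam}(h)/l$. So the expected number of split traces is $\OO(8^j\Lambda)$. We attain this bound deterministically by trying all relevant radii and fixing the order by conditional expectations.

Each division creates at least two parts of positive mass, so there are fewer than $|J|$ divisions. A division splits $\OO(b\mu(C)g)$ new traces, and increases $\Psi=\sum_C\mu(C)^{1-\varepsilon}$ by $\mu(C)^{1-\varepsilon}g\ge\mu(C)g$. Hence $\OO(b\Psi)$ traces are split at the end.

Let $\mu_1\ge\mu_2\ge\cdots$ be the final masses. Let $s$ be the largest index with $\mu_s\ge1/(2s^2)$, which exists because $\sum_i1/(2i^2)<1$. By concavity, $\Psi\le s^\varepsilon+\OO(1)$. If $s<t^{100}$, then (i) and (ii) follow. Otherwise, let $r=\lfloor s^{1/100}\rfloor\ge t$. Take the $r^{100}$ heaviest parts as pieces, each of mass at least $1/(2s^2)=r^{-\OO(1)}$. The hubs are $\delta(Q)$ and the hyperedges whose traces are split. They include the entire boundary of every piece, and their number is $\OO(w\sqrt t\,r^{1/10})\le wr$.
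\end{proof}

\subsection{Removing Small Sets with Small Boundary}
\begin{lemma}\label{lem:iso}
Let $0<x\le w$, $M>0$ and $|\delta(Q)|\le wt$. One can compute either a system of order at least $t$ that is heavy for $J$, or a set $J'\subseteq J$ and disjoint sets $P_1,P_2,\ldots\subseteq Q$ such that
\begin{enumerate}
\item[(i)] every $P\subseteq Q$ with $\partial(P)\le x$ and $\mu(P)\le M$ has $\mu(P\cap J')\le1/t$;
\item[(ii)] $\partial(P_i)\le3x$ and $t^{-301}\le\mu(P_i)\le3M$ for all $i$, and $\sum_i\mu(P_i)\ge\mu(J\setminus J')/2-2/t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:exp} with $b=5xt$ and parameter $t^3$, and assume that it returns a partition. For each of the at most $t^{300}$ heaviest parts $C$ of positive mass, find $P_C\subseteq Q$ that minimizes
\[
\frac{\partial(P)}x+\frac{\mu(P)}M+\frac{6\mu(C\setminus P)}{\mu(C)} .
\]
Let $J'$ consist of the leaves of $J$ in those parts $C$ for which the minimum exceeds $3$. For such a part and a set $P$ as in (i), we have $\mu(C\setminus P)>\mu(C)/6$. Thus $\mu(C\cap P)\le5\min(\mu(C\cap P),\mu(C\setminus P))$. Summing and using Lemma~\ref{lem:exp}(iii), we get $\mu(P\cap J')\le5x/b=1/t$.

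For each other part considered, $\partial(P_C)\le3x$, $\mu(P_C)\le3M$ and $\mu(P_C\cap C)\ge\mu(C)/2$. So the union of these sets $P_C$ has mass at least $(\mu(J\setminus J')-1/t)/2$. We uncross them as in~\cite{ST}. While two sets intersect, inequality \eqref{eq:posi} for the traces lets us subtract one of them from the other without increasing its value of $\partial$. This preserves the union and decreases the total size. Finally, we discard the sets of mass below $t^{-301}$, which loses mass at most $1/t$.
\end{proof}

\subsection{Finding an Almost Monochromatic Set}
\begin{lemma}\label{lem:almost}
Under the assumptions of Theorem~\ref{thm:wall}, one can compute outcome (b), outcome (c), or a set $J'\subseteq J$ of size at least $r^{-\OO(1)}|J|$ with the following property. Every witness with $|S\cap\cE|\le w/r^2$ has a class that misses at most $r^{-440}|J'|$ leaves of $J'$.
\end{lemma}
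\begin{proof}
Let $x=w/r^2$. We grow a tree of pairs $(P,J_P)$ with $J_P\subseteq J\cap P$, starting from $(Q,J)$. A pair is processed if $|J_P|>r^{-202}|J|$. Its children will be disjoint subsets of $P$ with the following properties.
\begin{itemize}
\item Each child receives between an $r^{-\OO(1)}$ fraction and a $1/16$ fraction of $J_P$.
\item The square roots of these fractions sum to at least $1$.
\item Each child splits $\OO(xr^{2/5})$ traces of $\cE$ on $P$.
\end{itemize}
The depth is therefore $\OO(\log r)$. So every set $P$ in the tree splits $\OO(xr^{2/5}\log r)\le w/(2r)$ traces of $\cE$ on $Q$. In particular, $|\delta(P)|\le2wr$.

To process $(P,J_P)$, apply Lemma~\ref{lem:exp} to it with $t=r^4$ and $b=2^{22}x$. If this call or the one below returns a system, we have outcome (c). If all parts have mass at most $1/16$, the children are the parts of mass at least $t^{-101}$. Their total mass is at least $1/2$, so the three properties hold.

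Otherwise, let $C$ be a part of mass more than $1/16$, and let $J_C=J_P\cap C$. Consider a witness with $|S\cap\cE|\le x$. A union of its classes splits at most $x$ traces. By Lemma~\ref{lem:exp}(iii), such a union either contains or misses at most a $2^{-18}$ fraction of $J_C$. Adding the classes one at a time, we see that some class $X$ misses at most a $2^{-18}$ fraction of $J_C$.

Apply Lemma~\ref{lem:iso} to $P$ and $J_C$, with $M=2^{-18}$ and parameter $2r^{440}$. If $|J'|\ge|J_C|/2$, we stop and output $J'$. It has the required property by Lemma~\ref{lem:iso}(i) applied to $P\setminus X$. Otherwise, the children are the pairs $(P_i,J_C\cap P_i)$. Each receives at most a $2^{-16}$ fraction of $J_P$. Together they receive at least $|J_C|/8\ge2^{-7}|J_P|$ leaves. So the three properties hold again.

Suppose that the tree is completed. Its unprocessed pairs satisfy $r^{-\OO(1)}|J|\le|J_P|\le r^{-202}|J|$ and $\sum\sqrt{|J_P|}\ge\sqrt{|J|}$. Hence there are at least $r^{101}$ of them. Let $K=\delta(Q)\setminus\cE$. A hyperedge of $\delta(P)\setminus K$ either has its trace on $Q$ split by $P$, or belongs to $\delta(Q)$ and meets $Q$ only in $P$. At most $2r^2$ of the disjoint sets $P$ have more than $w/(2r)$ hyperedges of the second kind. Any $r^{100}$ of the others give outcome (b).
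\end{proof}

\subsection{From Almost Monochromatic to Monochromatic}
\begin{lemma}\label{lem:exact}
Given $r$ and a nonempty set $J\subseteq R$ of leaves, one can compute either a system of order at least $r$ that is heavy for $J$, or a set $J'\subseteq J$ with $|J'|\ge|J|/2$ and the following property. If a class of a witness misses at most $r^{-110}|J|$ leaves of $J$, then it contains $J'$.
\end{lemma}
\begin{proof}
Let $r_i=r^{2^i}$ and $q_i=r_i^{-110}|J|$. We construct sets $J=J_0\supseteq J_1\supseteq\cdots$ such that every class $X$ as in the statement misses at most $q_i$ leaves of $J_i$. Round $i$ will remove at most $2|J|/r_i$ leaves, so at least $|J|/2$ leaves remain at all times. As soon as $q_i<1$, we output $J_i$.

In round $i$, apply Lemma~\ref{lem:cutoff} to the singletons of $J_i$, with $q=q_i$ and $m=12r_i$. The resulting set $Y$ has $|\delta(Y)|\le2w$, and omits at most $288r_i^2q_i\le|J|/r_i$ leaves of $J_i$. For each witness under consideration, $|S\cap E(Y)|\le x:=w/(3r_i)$.

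Apply Lemma~\ref{lem:iso} to $Y$, $J_i\cap Y$ and $\cE=E(Y)$, with this $x$, $M=2r_i^{-110}$ and $t=r_i^{220}$. If it returns a system, we are done. Otherwise, let $J_{i+1}$ be the set of leaves that it returns. The set $Y\setminus X$ has $\partial(Y\setminus X)\le x$ and mass at most $M$. So $X$ misses at most $|J|/t=q_{i+1}$ leaves of $J_{i+1}$.

If this second step removes at most a $1/r_i$ fraction of $J_i\cap Y$, the round is complete. Otherwise, the disjoint sets given by Lemma~\ref{lem:iso}(ii) have total mass at least $1/(3r_i)$, and each has mass between $r_i^{-\OO(1)}$ and $6r_i^{-110}$. So there are at least $r_i^{100}$ of them. Each has at most $3x=w/r_i$ boundary hyperedges outside $\delta(Y)$. With hub set $\delta(Y)$, they give a system of order $r_i$ that is heavy for $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Apply Lemma~\ref{lem:almost}, and then apply Lemma~\ref{lem:exact} with parameter $r^4$ to the set that it returns. If either lemma returns a system, we have outcome (b) or (c). Otherwise, we obtain $J'\subseteq J$ with $|J'|\ge r^{-\OO(1)}|J|$ that lies in a class $X$ of every witness with $|S\cap\cE|\le w/r^2$. Among the sets $Z$ with $J'\subseteq Z\subseteq Q$ that minimize $|\delta(Z)|$, compute an inclusion-minimal one. By Lemma~\ref{lem:ex}(b), $Z\cap X$ is also a minimizer. Hence $Z\subseteq X$, and we have outcome (a).
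\end{proof}

This completes the proofs of Theorems~\ref{thm:kernel} and~\ref{thm:cover}.

\section{Ruling Out Polynomial Kernels for \textsc{Judicious Bipartition}}\label{sec:jb}
\begin{proof}[Proof of Theorem~\ref{thm:jb}]
We give an OR-cross-composition~\cite{BJK} from the NP-hard problem \textsc{Min Bisection}~\cite{GJS}. As in the lower bound of van Bevern et al.~\cite{BFSS} for that problem, we place the instances in series. Let $G_1,\ldots,G_\ell$ be graphs with the same even number $n$ of vertices and the same cut budget $p<n^2$. Let $a=n^3/2+p$.

Build a digraph from the disjoint union of the graphs $G_i$ and new vertices $s_0,\ldots,s_\ell$. Replace each edge by two opposite arcs. From each vertex of $G_i$, add $n^2$ arcs to $s_{i-1}$ and $n^2$ arcs to $s_i$. Call a vertex set $X$ \emph{good} if $s_0\in X$, $s_\ell\notin X$, at most $a$ arcs leave $X$, and at most $a$ arcs enter $X$.

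If $X$ is good, choose $i$ with $s_{i-1}\in X$ and $s_i\notin X$. Suppose that $X$ contains $y$ vertices of $G_i$ and cuts $z$ of its edges. Then $n^2y+z\le a$ and $n^2(n-y)+z\le a$. So $y=n/2$ and $z\le p$. Conversely, one side of such a bisection of $G_i$, together with $s_0,\ldots,s_{i-1}$ and all earlier graphs, is good.

Now create vertices $v^+$ and $v^-$ for each vertex $v$ of the digraph, and join them by $a+1$ parallel edges. Join $s_0^+$ and $s_\ell^+$ in the same way. For each arc $(u,v)$, add an edge $u^+v^-$. Set $k_1=k_2=a$. Every solution $(V_1,V_2)$ separates all pairs $v^+,v^-$, so it is balanced. It also separates $s_0^+$ from $s_\ell^+$, and by symmetry we may assume that $s_0^+\in V_1$. Let $X=\{v:v^+\in V_1\}$. The edges inside $V_1$ correspond to the arcs leaving $X$, and the edges inside $V_2$ to the arcs entering $X$. So a solution of JB, or of BJB with equal sides, exists if and only if some $G_i$ is a positive instance. The parameter $2a$ is polynomial in $n$.
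\end{proof}

\end{document}
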